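# Exact ballistic and complex-diffusive spin correlations in integrable rotationally symmetric dynamics on a discrete space-time lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine rigorously the scaling limits of all spin-spin correlation functions of the Krajnik–Prosen circuit in its maximum entropy states, for every time step $\tau>0$ and every magnetization $0<|\mu|<1$. The longitudinal correlator converges under ballistic scaling to an explicit profile, and the transferred magnetization converges to a Gaussian field. The transverse correlator converges under diffusive scaling to a Gaussian with an explicit complex diffusion constant. As $\mu\to0$ this constant diverges as $(24\zeta(3)/\pi^3+i)\tau/\mu$. The two widths then meet at $t\sim\mu^{-3}$, on the Kardar-Parisi-Zhang scale $t^{2/3}$. The proof rests on an exact identity for inserting a soliton into an equilibrium configuration and uses no hydrodynamic assumption.

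## 1 Introduction

Generalized hydrodynamics (GHD) predicts the large-scale correlations of an integrable system from the densities, velocities and dressed charges of its quasiparticles [2,3]. Derivations from interacting equations of motion are scarce. The standard example is the hard-rod gas [4], and Aggarwal and Nicoletti have recently treated the Toda lattice [5]. Magnets pose further difficulties: their Lax problem is not self-adjoint, their solitons carry two continuous labels, and their conserved spin components do not commute.

Krajnik and Prosen [1] constructed an integrable SO(3) invariant circuit of classical spins and simulated its spin correlator. They observed Kardar-Parisi-Zhang (KPZ) scaling at magnetization $\mu=0$ and ballistic scaling otherwise. They asked for a theory of the ballistic profiles and of the crossover at small $\mu$.

For the quantum Heisenberg chain, the exponent $3/2$ has since been derived to leading power [6], while the scaling function remains open [7]. For magnetized classical chains, Bastianello, Krajnik and Ilievski obtained GHD from a semiclassical limit of the thermodynamic Bethe ansatz, noting that a classical justification was missing [8]. Krajnik, Ilievski and Prosen found numerically that transverse correlations spread with a complex diffusion constant, and left its calculation as an open problem [9].

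Here we prove both the ballistic and the complex-diffusive law, with all constants, for every $\mu\ne0$. To our knowledge neither law had been proved for an interacting classical spin chain. We also find the exact small-$\mu$ asymptotics that enter the kinetic argument for the exponent $3/2$ [10]. We do not prove KPZ scaling at $\mu=0$ itself.

In the first part (section 2) we turn the Darboux transformation into an integration by parts formula for the equilibrium measure. In the second part (section 3) we state the limit theorems and deduce them from this formula. Three longer estimates are proved in the appendices.

## 2 Integrable dynamics and soliton insertion

### 2.1 Definition of the model

The gate of [1] acts on two unit vectors by
$$\Phi_\tau(\mathbf S_1,\mathbf S_2)=\frac{(\varsigma^2\mathbf S_1+\tau^2\mathbf S_2+\tau\,\mathbf S_1\times\mathbf S_2,\ \varsigma^2\mathbf S_2+\tau^2\mathbf S_1+\tau\,\mathbf S_2\times\mathbf S_1)}{\varsigma^2+\tau^2},$$
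where $\varsigma^2=(1+\mathbf S_1\cdot\mathbf S_2)/2$. One period applies it to all pairs $(2j,2j+1)$ of an infinite chain and then to all pairs $(2j-1,2j)$.

The initial spins are independent, with density proportional to $e^{hS^3/2}$. Thus
$$\mu=\mathbb E S^3=\mathcal L(h/2),\qquad \mathcal L(s)=\coth s-1/s .$$
We fix $\tau>0$ and $h>0$. Negative $\mu$ is obtained by a rotation.

Place the spins on the edges of $\mathbb Z^2$. The initial ones occupy the staircase $\dots\to(0,0)\to(1,0)\to(1,1)\to\dots$, with site $0$ starting at the origin. A gate maps the lower and right sides of a unit square to its left and upper sides. After $t$ periods the even site $x$ starts at the vertex $(x/2-t,\,x/2+t)$. A *path* always means an up-right path.

Since the gate conserves spin, there is a height function $H$ on $\mathbb Z^2$ with $H(0)=0$ and increment $S^3-\mu$ along each edge. The magnetization transferred across the origin is $J_t=-H(-t,t)$.

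### 2.2 Exchange relation and Darboux map

For $z=u+iy$ in the upper half-plane $\mathbb H$ and a unit vector $\mathbf n$, put
$$\ell_z(\mathbf n;\lambda)=\lambda-u-iy\,\mathbf n\cdot\boldsymbol\sigma .$$
Then $\ell_z(-\mathbf n)\ell_z(\mathbf n)=(\lambda-z)(\lambda-\bar z)$. Also $\ell_z(\mathbf n;z)=2iy\,\Pi_\xi$, where $\Pi_\xi$ is the orthogonal projector onto a line $\xi\subset\mathbb C^2$.

We identify $\mathbf n$ with $\xi$, so that $-\mathbf n$ corresponds to $\xi^\perp$, and represent lines by unit vectors. Let $d(\xi,\eta)=|\xi\wedge\eta|$, which is half the chordal distance. Let $d\xi$ be the uniform probability measure, and set
$$p(\xi)=p_y(\xi)=\frac{hy}{\sinh hy}\,e^{hy\,n^3},\qquad p^\perp(\xi)=p(\xi^\perp).$$
For $y=1/2$ the density $p$ is the law of a spin.

For $z\ne z'$ the refactorization problem (cf. [11])
$$\ell_{z'}(\mathbf s)\,\ell_z(\mathbf n)=\ell_z(\mathbf n')\,\ell_{z'}(\mathbf s')\tag{1}$$
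has a unique solution. Indeed, setting $\lambda=z$ forces $\xi'=\ell_{z'}(\mathbf s;z)\xi$. With this choice, $\ell_z(-\mathbf n')\ell_{z'}(\mathbf s)\ell_z(\mathbf n)$ vanishes at $z$. Its coefficients are quaternions, so it also vanishes at $\bar z$. Division by $(\lambda-z)(\lambda-\bar z)$ gives $\ell_{z'}(\mathbf s')$.

The map (1) commutes with rotations and conserves $y\mathbf n+y'\mathbf s$. It therefore rotates each circle of pairs on which this vector is fixed. Hence it preserves $p_y\otimes p_{y'}$, an instance of the independence preserving property studied in [12].

Let $z_\pm=(\pm\tau+i)/2$. For $(z,z')=(z_+,z_-)$, Eq. (1) is the RLL relation proved in [1], with $(\mathbf s',\mathbf n')=\Phi_\tau(\mathbf n,\mathbf s)$. Attach $\ell_{z_+}(\mathbf S)$ to horizontal edges and $\ell_{z_-}(\mathbf S)$ to vertical edges. Two facts follow:

- The spins along any path are independent, with the equilibrium law.
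- The product $M_{XY}(\lambda)$ along a path from $X$ to $Y$, with later edges on the left, depends only on $X$ and $Y$.

Now fix a rectangle with lower left corner $O$ and upper right corner $R$. Write $S$ for its spin configuration and $\mathbb P$ for the law of $S$. Given $z\neq z_\pm$ and a line $\xi$, let $\xi_X=M_{OX}(z)\xi$, with unit vector $\mathbf n_X$. Applying (1) on each edge defines the Darboux transform $S'$:
$$M_{XY}\,\ell_z(\mathbf n_X)=\ell_z(\mathbf n_Y)\,M'_{XY}.\tag{2}$$
It has three properties.

1. The difference $H(Y)-H(X)$ changes by $-2y(n_Y^3-n_X^3)$.
2. The map $\mathcal I:(S,\xi)\mapsto(S',\xi'=\xi^\perp)$ is an involution, and $\xi_X'=\xi_X^\perp$. To see this, multiply (2) by $\ell_z(-\mathbf n_Y)$ on the left and by $\ell_z(-\mathbf n_X)$ on the right.
3. If $(S,\xi)$ has law $\mathbb P\otimes p$, then so does $(S',\xi_R)$.

Take independent lines $\eta^+\sim p$ and $\eta^-\sim p^\perp$. By properties 2 and 3, the *probes*
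$$\varphi_X^+=M_{OX}(z)\eta^+,\qquad \varphi_X^-=M_{XR}(z)^{-1}\eta^-$$
have laws $p$ and $p^\perp$. At each vertex they are independent. Their third components $n_X^\pm$ have means $\pm\mathcal L(hy)$.

### 2.3 Lyapunov exponents

In the rest of this section $z$ ranges over a compact set $K\subset\mathbb H$, on which constants may depend. Write
$$\psi_{XY}=\frac{M_{XY}(z)}{\sqrt{\det M_{XY}(z)}},\qquad g_{XY}=\log\|\psi_{XY}\|,\qquad g_X=g_{OX}.$$
A single edge has $g=\frac12\log|(z-\bar z_\pm)/(z-z_\pm)|$. Let $\Lambda(z)$ be one plus the larger of these two values, so that $\Lambda\in L^2(K)$.

For $\psi\in SL_2(\mathbb C)$ with norm $e^g$ and most contracted line $e(\psi)$, put $s=d(\xi,e(\psi))^2$. Then
$$\|\psi\xi\|^2=e^{2g}s+e^{-2g}(1-s),\qquad d(\psi\xi,\psi\eta)=\frac{d(\xi,\eta)}{\|\psi\xi\|\,\|\psi\eta\|}.\tag{3}$$
Under $d\xi$ the variable $s$ is uniform on $[0,1]$, and the Jacobian of $\psi$ is $\|\psi\xi\|^{-4}$.

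*Loss of memory.* Let $\psi$ be the product along $N$ edges. If $\xi,\eta,\psi$ are independent and the two lines have bounded densities, then
$$\mathbb E\,d(\psi\xi,\psi\eta)\le C\,\mathbb E e^{-2g}\le Ce^{-cN}.\tag{4}$$
The first inequality follows from (3). For the second we follow Furstenberg [13] and use the unitary operators $F(\xi)\mapsto\|\psi\xi\|^{-2}F(\psi\xi)$ on $L^2(d\xi)$.

For one edge with a uniform spin, the averaged operator has a positive, rotation invariant kernel. By Schur's test its norm is $\int\|\psi\xi\|^{-2}d\xi=2g/\sinh 2g<1$. The equilibrium law dominates a multiple of the uniform law, so its averaged operator has norm at most $e^{-c}$. Finally, $e^{-2g}\le\int\|\psi\xi\|^{-2}d\xi$.

*Additivity.* Put $d_X^+=d(\eta^+,e(\psi_{OX}))$ and $d_X^-=d(\eta^-,e(\psi_{XR}^{-1}))$. By (3),
$$e^{g_R}\ge|\psi_{OR}\eta^+\wedge\eta^-|\ge e^{g_X+g_{XR}}\,d_X^+\,d_X^-\,d(\varphi_X^+,\varphi_X^-).$$
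Hence
$$\delta_X:=g_X+g_{XR}-g_R\ge0,\qquad \mathbb E\,\delta_X\le C.\tag{5}$$

*Growth.* Direct multiplication gives $\|\ell_{z_\pm}(\mathbf S;z)\xi\|^2=(u\mp\tau/2)^2+r^2$, with $r=|y\mathbf n+\mathbf S/2|$. For $\xi\sim p$ independent of $\mathbf S$, the density of $r$ is proportional to $\sinh hr$ between $r_\pm=|y\pm\frac12|$. The mean logarithmic growth of $\psi\eta^+$ per edge is therefore $\gamma_\pm(z)=\gamma(u\mp\tau/2,y)$, where
$$\gamma(u,y)=\frac{\int_{r_-}^{r_+}\log(u^2+r^2)\sinh(hr)\,dr}{2\int_{r_-}^{r_+}\sinh(hr)\,dr}-\frac14\log\big[(u^2+r_-^2)(u^2+r_+^2)\big].\tag{6}$$

We use the Efron–Stein inequality [14] in the following form. If $Z$ is a function of independent variables and $Z_j$ does not depend on the $j$th one, then $\operatorname{Var}Z\le\sum_j\mathbb E(Z-Z_j)^2$.

Deleting one factor $\ell$ from $\log|M_{OR}\eta^+\wedge\eta^-|$ lowers it by
$$\log|\ell\varphi^+\wedge\varphi^-|-\log|\varphi^+\wedge\varphi^-|.\tag{7}$$
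Here $\varphi^\pm$ are the probes entering that edge, which are independent of each other and of its spin. The variable (7) is square integrable, so the variance grows at most linearly with the number of edges. Consequently
$$g_X/t\to a\gamma_++b\gamma_-\ \text{ in }L^1,\qquad\text{if }(X-O)/t\to(a,b).\tag{8}$$
By (4), $\gamma_\pm>0$. Since $\gamma_\pm$ is at most the single-edge value of $g$, we also have $\int\gamma_\pm\,du\le\pi/2$.

### 2.4 The insertion identity

For fixed $(S,\xi)$, the vector $v(\lambda)=M_{OX}(\lambda)\xi$ defines a rational map to the sphere. Let $\xi_X^\#=|v\wedge\partial_\lambda v|/\|v\|^2$ at $\lambda=z$. The Jacobian of this map is $(\xi_X^\#)^2/\pi=\Delta\log\|v\|/2\pi$.

Apply (2) for the pair $O,X$, and its $\lambda$-derivative, to $\xi^\perp$ at $\lambda=z$. We obtain $M'\xi^\perp\parallel\xi_X^\perp$ and
$$M\xi^\perp=M'\xi^\perp+2iy\,\Pi_{\xi_X}(\partial_\lambda M')\xi^\perp .$$
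The components along $\xi_X^\perp$ and $\xi_X$ give
$$\|\psi_{OX}'\xi'\|=\|\psi_{OX}\xi\|^{-1},\qquad 2y\,(\xi_X')^\#=c_X:=|\langle\psi_{OX}\xi,\psi_{OX}\xi^\perp\rangle|.\tag{9}$$

Define
$$\nu(d\xi)=\frac{c_R^2\,d\xi}{4\|\psi_{OR}\xi\|^4},\qquad \rho(y)=\frac{h^2}{\pi\sinh^2hy},\qquad \mathcal N_X=\frac{p(\xi)\,p^\perp(\xi_X)\,(\xi_X^\#)^2}{\pi}.$$
Then for every measurable $F\ge0$ we have the exact identity
$$\rho(y)\,\mathbb E\!\int\nu(d\xi)\,F(S',\xi')=\mathbb E\!\int d\xi\;\mathcal N_R\,F(S,\xi).\tag{10}$$
Indeed, property 3 and (9) give
$$\mathbb P(dS)\,p(\xi)\,d\xi=\mathbb P(dS')\,p(\xi_R)\,\|\psi_{OR}\xi\|^4\,d\xi'.$$
Multiplying by $\rho\,c_R^2/(4p(\xi)\|\psi_{OR}\xi\|^4)$ and using $p\,p^\perp=\pi\rho y^2$ proves (10).

The right side of (10) is a density of eigenvalues of the Lax problem. The left side inserts a soliton with label $z$. We now show that
$$r(\xi)=-\tfrac12\log d(\xi,e(\psi_{OR}))$$
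serves as its position.

Put $s=e^{-4r}$ and $\epsilon=e^{-4g_R}$. Since $c_R=2\sinh(2g_R)\sqrt{s(1-s)}$, the density of $\nu$ in the variable $r\geq 0$ is
$$\frac{(1-\epsilon)^2(1-s)s^2}{(s+\epsilon(1-s))^2}.$$
This lies between $1-2\epsilon-s-2\epsilon/s$ and $\min(1,s^2/\epsilon^2)$. Thus $\nu\le dr$, and $\nu$ differs from Lebesgue measure on $[0,g_R]$ by a bounded total variation.

Next, $\|\psi_{OX}e(\psi_{OR})\|\le e^{g_{XR}-g_R}$, so (3) gives $d(e(\psi_{OR}),e(\psi_{OX}))\le e^{\delta_X-2g_X}$. For $1\le r\le g_X-\delta_X-1$, the distance $d(\xi,e(\psi_{OX}))$ therefore lies within a factor $1\pm e^{-2}$ of $e^{-2r}$. In that range,
$$c_X\ge\tfrac12e^{2(g_X-r)},\qquad d(\xi_X,\varphi_X^+)\le 2e^{-2(g_X-r)}/d_X^+ .\tag{11}$$
For $r\le g_R$ we likewise have
$$d(\xi_X,\varphi_X^-)\le\frac{\|\psi_{OR}\xi\|}{\|\psi_{OX}\xi\|\,\|\psi_{XR}^{-1}\eta^-\|}\le 2e^{-2(r-g_X)}/d_X^- .$$
Let $\theta_X=\mathbb 1[r\le g_X]$. Integrating these bounds over $r$ and using (5), we find
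$$\mathbb E\!\int\nu(d\xi)\,\big|n_X^3-\theta_Xn_X^+-(1-\theta_X)n_X^-\big|\le C.\tag{12}$$

The identity (10) can be restricted to solitons on one side of a vertex. For $0\le f\in C_c^\infty(\mathbb H)$ put
$$Q_X(f)=\int\Big(\frac{\Delta f}{2\pi}-\rho f\Big)g_X\,d^2z .$$
Suppose that the rectangle has size $O(t)$ and that $X$ is at least $t$ edges from both $O$ and $R$. Appendix A shows that, for every bounded measurable $F(S)$,
$$\operatorname{Cov}(Q_X(f),F)=\int d^2z\,f\rho\;\mathbb E\!\int\nu(d\xi)\,\theta_X\,[F(S')-F(S)]+O(\|F\|_\infty\log^2t).\tag{13}$$

The magnetization is a limit of these observables. Put
$$m(y)=4y\,\mathcal L(hy),$$
which solves $m''=2\pi\rho m$. Appendix B constructs $f_j\in C_c^\infty(\mathbb H)$ with $0\le f_j\le m$ and $f_j\to m$ pointwise, such that
$$\lim_{j\to\infty}\limsup_{t\to\infty}\frac1t\operatorname{Var}\big[H(X)-H(O)+Q_X(f_j)\big]=0.\tag{14}$$

## 3 Correlation functions

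For even $x$ let $\mathbf A_x=\mathbf S_x+\mathbf S_{x+1}$ and $A^+=A^1+iA^2$. Define
$$C(x,t)=\tfrac12\operatorname{Cov}\big(A_x^3(t),A_0^3(0)\big),\qquad C^\perp(x,t)=\tfrac12\mathbb E\big[A_x^+(t)\overline{A_0^+(0)}\big].$$
The correlator simulated in [1] is $C/2$. By axial symmetry, $C$ and $C^\perp$ determine the whole correlation tensor. Sums over $x$ run over even integers, and test functions $\phi$ belong to $C_c^\infty(\mathbb R)$.

**Theorem 1.** *As $t\to\infty$, the field $t^{-1/2}H(\lfloor ta\rfloor,\lfloor tb\rfloor)$ converges, in finite-dimensional distributions and moments, to the centred Gaussian field with stationary increments and variance*
$$V(a,b)=\int_{\mathbb H}\rho\,m^2\,|a\gamma_++b\gamma_-|\,d^2z .$$
*In particular, $J_t/\sqrt t$ is asymptotically normal with variance $D_s=V(1,-1)>0$. Moreover,*
$$\sum_xC(x,t)\,\phi(x/t)\to\int_{\mathbb H}\rho\,m^2\,\frac{\gamma_++\gamma_-}2\,\phi(v)\,d^2z,\qquad v=2\,\frac{\gamma_+-\gamma_-}{\gamma_++\gamma_-}.\tag{15}$$

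**Theorem 2.** *With $\chi_\perp=\mathbb E|S^+|^2=4\mu/h$,*
$$\sum_xC^\perp(x,t)\,\phi(x/\sqrt t)\to\chi_\perp\!\int\frac{e^{-s^2/4\mathfrak D}}{\sqrt{4\pi\mathfrak D}}\,\phi(s)\,ds,\qquad \mathfrak D=\frac{D_s}{2\mu^2}+\frac{i\tau}\mu.\tag{16}$$

Eq. (15) has the form predicted by GHD, with dressed magnetization $m$ and effective velocity $v$. The constant $D_s$ is the Drude self-weight of [2].

### 3.1 Longitudinal correlations

We prove Theorem 1 by Stein's method. Fix points $\mathbf x_k\in\mathbb R^2$ and real weights $w_k$ with $\sum_k w_k=0$. Put $X_k=\lfloor t\mathbf x_k\rfloor$ and
$$W=t^{-1/2}\sum_kw_kH(X_k).$$
Choose corners $O,R$ proportional to $t$ and far enough out for (13) to hold. By (8), $g_{X_k}/t$ tends to a constant $G_k(z)$.

Property 1 gives $W(S')-W(S)=-2yt^{-1/2}\sum_kw_kn^3_{X_k}$. The mass of $\nu$ is $O(t\Lambda)$, so (13) with $F=e^{iqW}$ yields
$$\frac1{\sqrt t}\operatorname{Cov}\Big(\sum_kw_kQ_{X_k}(f),e^{iqW}\Big)=-iq\sum_{k,l}w_kw_l\!\int\! d^2z\,f\rho\,\frac{2y}t\,\mathbb E\Big[e^{iqW}\!\!\int\!\nu(d\xi)\,\theta_{X_k}n^3_{X_l}\Big]+o(1).$$
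By (12) and (8), for each $z\ne z_\pm$,
$$\frac1t\int\nu(d\xi)\,\theta_{X_k}n^3_{X_l}=\min(G_k,G_l)\,(n^+_{X_l}-n^-_{X_l})+G_k\,n^-_{X_l}+o(1)\quad\text{in }L^1 .$$

We claim that $n^\pm_{X_l}$ decorrelates from $e^{iqW}$. By (4), up to an error $Ce^{-cN}$, it can be replaced by a bounded function of $N$ consecutive horizontal spins next to $X_l$. Translate the whole expectation by $j(N,N)$ and average over $1\le j\le N'$. The translated spin functions are independent, because their edges are disjoint and lie on one path. Meanwhile $W$ changes by only $O(NN'/\sqrt t)$. Letting $t$, then $N'$, then $N$ tend to infinity proves the claim.

We may thus replace $n^\pm$ by $\pm\mathcal L(hy)$. The term $G_kn^-$ drops out because $\sum_lw_l=0$. Now use dominated convergence in $z$, take $f=f_j$, and apply (14). Since $\rho m^2\gamma_\pm$ is integrable, we obtain
$$\mathbb E[We^{iqW}]=iq\,\Sigma\,\mathbb E e^{iqW}+o(1),$$
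where
$$\Sigma=\sum_{k,l}w_kw_l\int\rho m^2\min(G_k,G_l)\,d^2z=-\frac12\sum_{k,l}w_kw_lV(\mathbf x_k-\mathbf x_l).$$

Each $H(X_k)$ is a difference of two sums of $O(t)$ independent, bounded, centred variables. Hence all moments of $W$ are bounded. The characteristic function of any subsequential limit solves $F'(q)=-q\Sigma F(q)$, so the limit is Gaussian with variance $\Sigma$.

Finally, let $V_t(x)=\operatorname{Var}H(x/2-t,x/2+t)$. Translation invariance gives
$$4C(x,t)=V_t(x+2)-2V_t(x)+V_t(x-2).$$
When $x/t\to s$, we have just shown that $V_t(x)/t\to\frac12\int\rho m^2(\gamma_++\gamma_-)|s-v|\,d^2z$. Two summations by parts give (15). ∎

### 3.2 Transverse correlations

Set $\lambda=\sqrt t/k$. Normalize each Lax factor to determinant one, choosing the branch that equals $\mathbb 1$ at $k=0$. Take $O=(-t,0)$, $P=(0,0)$ and $P'=(-t,t)$. The matrix $T(k)=\psi_{OP'}\psi_{OP}^{-1}$ transports along the time axis. Appendix C shows that for real $k$
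$$T(k)-e^{i\vartheta\sigma_3/2}\to0\ \text{ in probability},\qquad \vartheta=kJ_t/\sqrt t+\mu\tau k^2.\tag{17}$$

Fix $q=\mu k\ne0$ and a window of $L=2\lfloor\varepsilon t\rfloor$ sites. For $s\in\{0,t\}$, let $\Psi_s\in SU(2)$ be the normalized Lax product over the sites $0,\dots,L-1$ at time $s$. Put
$$Y_s=\frac{2i}k\sqrt{\frac tL}\,(\Psi_s)_{21}(\Psi_s)_{11},\qquad \hat A_s=\frac1{\sqrt L}\sum_{0\le x<L}e^{-iqx/\sqrt t}A_x^+(s).$$
Path independence gives $\Psi_t=\tilde T\Psi_0T^{-1}$, where $\tilde T$ is a translate of $T$. At fixed $\varepsilon$ the variables $Y_s$ are bounded, so (17) implies $Y_t-e^{-i\vartheta}Y_0\to0$ in $L^2$.

To compare $Y_s$ with $\hat A_s$, write the product over the first $j$ sites as $D_jU_j$, where $D_j=e^{-iqj\sigma_3/2\sqrt t}$. Then $U_{j+1}=(1+B_j)U_j$, with independent matrices
$$B_j=-\frac{ik}{2\sqrt t}D_j^{-1}(\mathbf S_j\cdot\boldsymbol\sigma-\mu\sigma_3)D_j+O(1/t).$$
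The $U_j$ are unitary and $\mathbb EB_j=O(1/t)$. Burkholder's inequality therefore gives $\|U_j-1\|_{L^4}\le C\sqrt\varepsilon$, and then $\|U_L-1-\sum_jB_j\|_{L^2}\le C\varepsilon$. Hence $\|Y_s-\hat A_s\|_{L^2}\le C\sqrt\varepsilon+o(1)$, and
$$\limsup_{t\to\infty}\big\|\hat A_t-e^{-iqJ_t/\mu\sqrt t}\,e^{-i\tau q^2/\mu}\hat A_0\big\|_{L^2}\le C\sqrt\varepsilon.\tag{18}$$

Average $\mathbb E[e^{-i\vartheta}|\hat A_0|^2]$ over $N$ translations by multiples of $L$. The translates of $|\hat A_0|^2$ are independent, with mean $\chi_\perp$ and bounded variance. The translates of $\vartheta$ differ by $O(\sqrt{N\varepsilon})$ in $L^2$. Choosing $N\approx\varepsilon^{-1/2}$ and using Theorem 1, we find
$$\sum_x\Big(1-\frac{|x|}L\Big)_+C^\perp(x,t)\,e^{-iqx/\sqrt t}=\mathbb E\big[\hat A_t\overline{\hat A_0}\big]=\chi_\perp e^{-\mathfrak Dq^2}+O(\varepsilon^{1/4})+o(1).$$

By Cauchy–Schwarz the left side is bounded by $\chi_\perp$ for all $q$ and $L$. The same bound then holds without the triangular weight.

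Integrate against the Fourier transform $\hat\phi$. The triangular weight convolves $\hat\phi$ with a Fejér kernel of width $\sqrt t/L\to0$, which changes it by $o(1)$ in $L^1$. Dominated convergence, as $t\to\infty$ and then $\varepsilon\to0$, proves (16). ∎

Eq. (18) shows that long spin waves evolve freely up to a random rigid shift $J_t/\mu$, and that this shift causes all of the damping. Related heuristic ideas are the soft gauge modes of [15], the relation between diffusion and self-weight in [16], and the tracer picture of [7].

### 3.3 The limit $\mu\to0$

**Corollary 3.** *Let $D_w=\lim_{t\to\infty}t^{-2}\sum_xx^2C(x,t)$ be the spin Drude weight. As $\mu\downarrow0$,*
$$D_s\sim\frac{48\zeta(3)}{\pi^3}\tau\mu,\qquad \mathfrak D\sim\Big(\frac{24\zeta(3)}{\pi^3}+i\Big)\frac\tau\mu,\qquad D_w\sim\frac{32}3\tau^2\mu^2\log\frac1\mu .$$

To prove this, note that $C$ vanishes for $|x|>2t+2$. So $D_s$ and $D_w$ are the integrals of $|v|$ and $v^2$ against the measure in (15). With $b=y/(u^2+y^2+\frac14)$, Eq. (6) reads
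$$\gamma=\tfrac12\mathbb E\log(1+b\,\mathbf n\cdot\mathbf S)-\tfrac14\log(1-b^2)=\tfrac12b\mu\mathcal L(hy)+\big(\tfrac16+O(h^2)\big)b^2+O(b^3).$$
The expansion can be differentiated in $b$, which gives $|v|\le C/|z|$ for large $|z|$. Bounded sets of $z$ carry mass $O(h^2)$, and $h\sim6\mu$.

In the variable $hz=\alpha+i\beta$ we have
$$\frac\gamma{h^2}\to\Gamma=\frac{\beta\mathcal L(\beta)}{12(\alpha^2+\beta^2)}+\frac{\beta^2}{6(\alpha^2+\beta^2)^2},\qquad \frac v{\tau h}\to-\partial_\alpha\log\Gamma .$$
By dominated convergence, the profile (15) has a limit shape in the variable $x/(6\tau\mu t)$. It is the image of the measure
$$\frac{16}\pi\Big(\frac{\beta\mathcal L(\beta)}{\sinh\beta}\Big)^2\Gamma\,d\alpha\,d\beta$$
under $-\partial_\alpha\log\Gamma$, and it does not depend on $\tau$.

The bound on $v$ also gives convergence of the first absolute moment. With $c=\beta\coth\beta$,
$$\frac{D_s}{\tau h}\to\frac8{3\pi}\int_0^\infty\frac{c^3-c^2-c+1}{\beta^2\sinh^2\beta}\,d\beta=\frac{8\zeta(3)}{\pi^3}.$$
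To evaluate the integral, insert $\beta^s$, integrate by parts using $\int_0^\infty\beta^{s-1}\sinh^{-2}\!\beta\,d\beta=2^{2-s}(s-1)!\,\zeta(s-1)$, and continue to $s=0$. The four terms contribute $-\frac13$, $\frac13$, $\zeta(3)/\pi^2$ and $2\zeta(3)/\pi^2$.

For $D_w$, the complement of $A\le|z|\le1/(Ah)$ contributes $O_A(h^2)$. Inside this region, with relative errors that vanish as $h\to0$ and $A\to\infty$,
$$\rho m^2\simeq\frac{16h^2y^2}{9\pi},\qquad \gamma_\pm\simeq\frac{y^2}{6|z|^4},\qquad v\simeq\frac{4\tau u}{|z|^2}.$$
Integration in polar coordinates gives $\frac8{27}\tau^2h^2\log(1/h)$. ∎

The logarithm is the classical counterpart of the divergent Drude curvature found from GHD in [17].

## 4 Discussion and conclusions

Theorem 1 proves the ballistic scaling observed in [1] and identifies its profiles. Theorem 2 proves the complex diffusion law of [9] for this circuit and computes its constant. Both limits are established against test functions; we do not claim pointwise convergence.

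At small $\mu$ the longitudinal width is of order $\tau\mu t$, and the transverse width is of order $(\tau t/\mu)^{1/2}$. They coincide when $\tau t\mu^3\sim1$, where both equal $(\tau t)^{2/3}$. Corollary 3 thus agrees with the double-scaling ansatz of [10] and supplies the constants on its magnetized side.

Our limits are taken in the order $t\to\infty$, then $\mu\to0$, so this matching is not a proof of scaling inside the KPZ window. That would require a version of (13) and (14) uniform in $\mu$.

## A appendix: Localization of the insertion identity

We prove (13). Put $\mathcal T=\int d^2z\,f\int d\xi\,\mathcal N_X$ and $f_{\xi\eta}(z)=f(z)\,p(\xi)\,p^\perp(\eta)$. By the area formula, $\mathcal T$ is the sum of $f_{\xi\eta}$ over the zeros of $M_{OX}\xi\wedge\eta$, averaged over uniform $\xi$ and $\eta$. Using (3), we get
$$\mathcal T=\frac1{2\pi}\iiint\Delta f_{\xi\eta}\,\log|M_{OX}\xi\wedge\eta|=\frac1{2\pi}\int\Delta f\,\log\|M_{OX}\|+O(1).\tag{19}$$
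Thus $\mathcal T-\int f\rho g_X$ equals $Q_X(f)$ up to a deterministic constant and $O(1)$.

Define
$$\theta^0=\mathbb 1[1\le r\le g_X-\delta_X-3\log t],\qquad \mathcal T_0=\int d^2z\,f\int d\xi\,\mathcal N_R\,(\theta^0\circ\mathcal I).$$
By (10),
$$\mathbb E[\mathcal T_0F]=\int d^2z\,f\rho\;\mathbb E\!\int\nu(d\xi)\,\theta^0F(S').$$
By (5), $\mathbb E\,\nu(\theta_X-\theta^0)=O(\log t)$ and $\mathbb E|\nu(\theta_X)-g_X|=O(1)$. After replacing $F$ by $F-\mathbb EF$, it therefore suffices to show
$$\mathbb E|\mathcal T_0-\mathcal T|=O(\log^2t).\tag{20}$$
The means already agree within $O(\log t)$, by (10) for the two rectangles ending at $R$ and at $X$.

Let $\mathcal Z$ be the set of the $O(t)$ zeros of the two components of $M_{OX}(\lambda)\xi$. Logarithmic differentiation gives $\xi_X^\#\le Ct/\operatorname{dist}(z,\mathcal Z)$. By mollification choose a function $0\le\omega\le1$, depending only on $\mathcal Z$, such that:

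- $\omega=1$ within distance $t^{-3}$ of $\mathcal Z$;
- $\omega=0$ beyond distance $3t^{-3}$;
- $\|\omega\|_{C^2}\le Ct^6$.

If $\theta^0\circ\mathcal I=1$, then (9) and (11) give $\xi_X^\#\ge ct^6$. For large $t$ this forces $\omega=1$. Hence
$$\mathcal T_0\le\mathcal T_1:=\int d^2z\,f\int d\xi\,\mathcal N_R\,\omega .$$
Because of this inequality and the agreement of the means, (20) follows from $\mathbb E|\mathcal T_1-\mathcal T|=O(\log^2t)$.

Let $\eta_X$ be the line spanned by $(\operatorname{adj}M_{XR})\eta$. As in (19),
$$\mathcal T_1=\frac1{2\pi}\iiint\Delta(f_{\xi\eta}\omega)\Big[\log\|M_{OX}\xi\|+\log\|(\operatorname{adj}M_{XR})\eta\|+\log d(\xi_X,\eta_X)\Big].$$

*First term.* It equals $\pi^{-1}\iiint f_{\xi\eta}\,\omega\,(\xi_X^\#)^2$. With $\omega$ replaced by $1$, this is $\mathcal T+O(1)$. Where $\omega\ne1$ we have $\xi_X^\#\le Ct^4$.

Apply (9) and (10) to the rectangle ending at $X$. The mean error is then at most $C\int_K\mathbb E\,\nu\{c_X\le Ct^4\}\,d^2z$, where $\nu$ belongs to that rectangle and $K=\operatorname{supp}f$. By (11) this is $O(\log t)$.

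*Second term.* It equals $\pi^{-1}\iiint f_{\xi\eta}\,\omega\,(\eta_X^\#)^2\ge0$. Observe that
$$\int d\eta\,(\eta_X^\#)^2=\tfrac12\Delta\iint d\xi\,d\eta\,\log|M_{XR}\xi\wedge\eta|=\int d\xi\,\big((M_{XR}\xi)^\#\big)^2 .$$
By (10) for the rectangle from $X$ to $R$, the mean of this quantity is at most $Ct\Lambda(z)$. It is independent of $\omega$, whose support has area $O(t^{-5})$. Cauchy–Schwarz bounds the mean of the term by $Ct^{-3/2}$.

*Third term.* We compare with a short block, in the spirit of the avalanche principle [18]. Let $N=\lceil\log^2t\rceil$. Obtain $\tilde\xi$ and $\tilde\eta$ by propagating fresh uniform lines to $X$, through only the $N$ preceding and the $N$ following edges respectively. Put $D=d(\xi_X,\eta_X)$ and $\tilde D=d(\tilde\xi,\tilde\eta)$.

The uniform law is dominated by multiples of $p$ and $p^\perp$, so all propagated lines have bounded densities. Therefore $\mathbb E(D^{-1}+\tilde D^{-1})\le C$, and (4) gives $\mathbb E|D-\tilde D|\le Ce^{-cN}$. From $\log(1+s)\le\sqrt s$ and Cauchy–Schwarz,
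$$\mathbb E|\log D-\log\tilde D|\le Ce^{-cN/2}.$$
Replacing $D$ by $\tilde D$ thus costs $O(t^6e^{-cN/2})=o(1)$.

The lines $\tilde\xi,\tilde\eta$ are rational in $z$ of degree at most $N$. So $\Delta\log\tilde D$ is a signed measure of total variation $O(N)$. Since $f_{\xi\eta}\omega$ is bounded, the third term is $O(\log^2t)$ in $L^1$. This proves (20). ∎

## B appendix: Approximation of the magnetization

We prove (14). Let $\kappa:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take
$$f=m(y)\,\kappa_A\,(1-\kappa(y/\varepsilon)),\qquad \kappa_A=\kappa(|z|/A).$$
Since $m''=2\pi\rho m$, for $y\ge2\varepsilon$ the kernel $\Delta f/2\pi-\rho f$ equals
$$\mathcal B=(2\nabla m\cdot\nabla\kappa_A+m\Delta\kappa_A)/2\pi .$$
This is $O(1/A)$ and is supported in $A\le|z|\le2A$. On the strip $\varepsilon\le y\le2\varepsilon$ the kernel is bounded uniformly in $\varepsilon$, because $m=O(y^2)$ and $m'=O(y)$.

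On the support of $f$ we may replace $g_X$ by
$$G(z)=\iint p(\eta^+)\,p^\perp(\eta^-)\log|M_{OX}\eta^+\wedge\eta^-|\,d\eta^+d\eta^-,$$
since the difference is deterministic up to $O(1)$. For $y\le\frac14$ and $|z|\le2A$, the variable (7) has $L^2$ norm at most $C_A$. By the Efron–Stein and Jensen inequalities, the strip contributes at most $C_A\varepsilon\sqrt t$ to the standard deviation.

On the half-annulus we replace one Lax factor by the scalar $1/k=z\mp\tau/2$, instead of deleting it. The Efron–Stein increment becomes
$$U=\log|1-\tfrac i2kZ|,\qquad Z=\frac{(\mathbf S\cdot\boldsymbol\sigma)\varphi^+\wedge\varphi^-}{\varphi^+\wedge\varphi^-}.$$
Here $|Z|\le1/D$, with $D=d(\varphi^+,\varphi^-)$.

If $D\ge|k|$, then $|U|\le|k|/D$. The remaining set has uniform measure $|k|^2$, and on it $|U|\le C+|\log D|+|\log d(\ell\varphi^+,\varphi^-)|$. On $\{D\le\frac14\}$ the joint density of the probes is at most $Ce^{-hy}$. Hence
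$$\mathbb E[U^2;\,D\le\tfrac14]\le Ce^{-hy}A^{-2}\log^2A .$$

On $\{D>\frac14\}$ we have $U=\frac12\operatorname{Im}(kZ)+O(A^{-2})$. As $y\to\infty$ the probes concentrate at opposite poles, and $Z\to-S^3$ in probability. With $a(z)=y/(2|z|^2)$, it follows that
$$\|U-a(z)S^3\|_{L^2}=\begin{cases}O(A^{-1}\log A)&\text{for all }y,\\ o(A^{-1})&\text{uniformly for }y\ge\sqrt A.\end{cases}$$

The part of the half-annulus with $y<\sqrt A$ has area $O(A^{3/2})$. By Efron–Stein, the standard deviation of
$$\int_{y\ge2\varepsilon}\mathcal B\,\big[G-a(z)(H(X)-H(O))\big]\,d^2z$$
is therefore at most $\sqrt t$ times a quantity that vanishes as $A\to\infty$.

Finally, $m(y)\sim4y$ and $m'(y)\to4$ as $y\to\infty$. Rescaling $z$ by $A$ gives
$$\int\mathcal B\,a\,d^2z\to\frac1\pi\int_{\mathbb H}\Delta\big(y\kappa(|z|)\big)\frac y{|z|^2}\,d^2z=\frac12\int_0^\infty(r\kappa''+3\kappa')\,dr=-1 .$$
Letting $A\to\infty$, with $\varepsilon\to0$ sufficiently fast, proves (14). ∎

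## C appendix: Monodromy along the time axis

We prove (17), first for non-real $k$. Fix $k_0>0$. Consider $|k|=k_0$ such that $z=\sqrt t/k$ has $y\ge t^{1/4}$. Use the probes of the rectangle with $O=(-t,0)$ and $R=(0,t)$, written as $\varphi^+\propto(\zeta,1)^{\mathsf T}$ and $\varphi^-\propto(1,\zeta')^{\mathsf T}$.

Under $p$, the probability of $1-n^3>s$ is at most $e^{-hys}$. So, outside an event of probability $Ct^2e^{-ht^{1/8}}$, all $\zeta$ and $\zeta'$ are $O(t^{-1/16})$.

On an edge put $k_\pm=1/(z\mp\tau/2)=k/\sqrt t\pm\tau k^2/2t+O(t^{-3/2})$. On the good event, the second component of the forward probe is multiplied by a factor with logarithm
$$\log\frac{1+\frac i2k_\pm(S^3-S^+\zeta)}{\sqrt{1+k_\pm^2/4}}=\frac i2k_\pm(S^3-S^+\zeta)+\frac{k^2}{8t}\big((S^3)^2-1\big)+O(t^{-17/16}).$$
Subtract the sum along $OP$ from the sum along $OP'$.

- The terms with $S^+\zeta$, truncated at $|\zeta|\le Ct^{-1/16}$, form a martingale on each path, with variance $O(t^{-1/8})$.
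- The terms with $(S^3)^2-1$ cancel by the law of large numbers.
- The terms with $S^3$ give $-i\vartheta/2+o(1)$.

All errors tend to zero in $L^1$, uniformly on the arc.

The matrix $T$ maps both probe lines at $P$ to those at $P'$, and $\det T=1$. On the good event we conclude that
$$T=(1+o(1))\,\operatorname{diag}\big(e^{i\vartheta/2+o(1)},e^{-i\vartheta/2+o(1)}\big)\,(1+o(1)).$$
Since $\mathbb E|\vartheta|\le C$, this proves (17) for $\operatorname{Im}k<0$. The relation $T(\bar k)=\sigma_2\overline{T(k)}\sigma_2$ covers $\operatorname{Im}k>0$.

Multiplying the norms of single edges gives the deterministic bound $\log\|T\|\le Cty/|z|^2\le Cy$. This bound controls the bad event, so $\mathbb E\log\|T\|\le C$ on the arc. It also controls the remaining arcs $0\le y<t^{1/4}$, whose angular length is $O(t^{-1/4})$. Consequently
$$\mathbb E\oint_{|k|=k_0}\log\|T(k)\|\,|dk|\le C .$$

For large $t$, $T$ is holomorphic in $|k|\le k_0$, and $\log\|T\|$ is nonnegative and subharmonic. Poisson's formula then shows that $\sup_{|k|\le k_0/2}\|T\|$ is tight.

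By Montel's theorem, the differences in (17) form a tight family of random holomorphic functions on $|k|<k_0/2$. Every subsequential limit vanishes off the real axis, and hence everywhere. As $k_0$ is arbitrary, (17) holds for all real $k$. ∎
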